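\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem*{CondA}{$\mathbf A$}
\newtheorem*{CondK}{$\mathbf K(k)$}
\newtheorem*{CondP}{$\mathbf P(k)$}
\theoremstyle{definition}
\newtheorem*{TSC}{The Torsion Sign Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Det}{Det}

\title[The sign of the $L^2$--torsion]{The sign of the $L^2$--torsion of aspherical manifolds with special fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

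\begin{abstract}
L\"uck conjectured that a closed aspherical manifold of dimension $2k+1$ is $L^2$--acyclic and that $(-1)^k$ times its $L^2$--torsion is nonnegative. We prove this for all closed aspherical $5$--manifolds with virtually special fundamental group. In every odd dimension we prove it for the Davis manifolds of barycentric subdivisions of spheres, and for bundles over the circle whose fibre has virtually special fundamental group. The proofs rest on the anisotropy of an intersection form in characteristic two.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a finite complex. Suppose that its universal cover is $L^2$--acyclic and of determinant class, so that the boundary operators have positive Fuglede--Kadison determinants. The \emph{$L^2$--torsion} of $X$ is
$$\rho(X)=-\sum_i(-1)^i\ln\Det(\partial_i).$$
It is multiplicative in finite covers. For manifolds of odd dimension it takes the place of the Euler characteristic; see \cite{L}.

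We call a group \emph{special} if it embeds in a finitely generated right-angled Artin group. Coxeter groups and cocompactly cubulated hyperbolic groups are virtually special (\cite{HW1}, \cite{HW2}, \cite{A2}). For a finite flag complex $L$ we write $W_L$ for the right-angled Coxeter group and $\Sigma_L$ for the Davis complex \cite{D}. If $L$ is a sphere, the quotient of $\Sigma_L$ by a torsion-free subgroup of finite index is a closed aspherical manifold, called a \emph{Davis manifold} of $L$. The barycentric subdivision of a simplicial complex $L$ is denoted by $bL$.

The odd-dimensional counterpart of the Hopf Conjecture is due to L\"uck \cite[Conjecture 11.3]{L}.

\begin{TSC}
If $M$ is a closed aspherical manifold of dimension $2k+1$, then $\widetilde M$ is $L^2$--acyclic and of determinant class, and
$$(-1)^k\rho(M)\ge 0.$$
\end{TSC}

This is known in dimension $3$ (by \cite{LS} and geometrization), for hyperbolic and other locally symmetric manifolds (\cite{HeS}, \cite{Ol}), and in various situations where the torsion is zero, such as \cite{W}. In all these cases one computes $\rho(M)$. Here we find its sign for manifolds where no formula is known.

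We prove the conjecture for every closed aspherical $5$--manifold with virtually special fundamental group (Theorem \ref{five}). In all odd dimensions we prove it for the Davis manifolds of barycentric subdivisions (Theorem \ref{bary}), and for bundles over the circle whose fibre has virtually special fundamental group (Theorem \ref{fibred}). In the first two cases we obtain the stronger inequality
\begin{equation}\label{main}
(-1)^k\rho(M)\ \ge\ \sum_{p\text{ prime}} b_k(\pi_1M;\F_p)\ln p,
\end{equation}
where $b_k(\,\cdot\,;\F_p)$ is the mod $p$ version of the $L^2$--Betti number. We do not prove the conjecture in general. For an arbitrary virtually special fundamental group in dimension at least $7$ we need a finiteness hypothesis (Theorem \ref{FP}). We also do not treat the strict inequality that L\"uck predicts in negative curvature.

The method comes from Okun's paper \cite{O} on the Singer Conjecture. His idea is to make $L^2$--cohomology classes vanish by showing that they are isotropic for an intersection form which has no isotropic subspaces. He combines this with the removal of odd-dimensional vertices from \cite{DO}. The argument of \cite{O} has a gap, and we use none of its statements; its main unweighted conclusions were proved in another way by Avramidi, Okun and Schreve \cite{AOS2}. We show that the idea works if Hilbert space is replaced by a division ring of characteristic two. This choice is suggested by the anisotropy theorem of Papadakis and Petrotou for face rings \cite{PP}, and by the fact that the mod $p$ Singer Conjecture fails for odd $p$ \cite{AOS1}. (For recent work on the Singer Conjecture see \cite{AOS3} and \cite{OAI}.)

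We apply both of Okun's steps to an infinite cyclic cover of $M$, in order to concentrate its $L^2$--homology in degree $k$; compare \cite{Ch}. Together with the fibring theorem of Kielak \cite{K} and Fisher \cite{F}, this expresses the universal $L^2$--torsion of Friedl and L\"uck \cite{FL} as a rational number times a single noncommutative characteristic polynomial. Jensen's formula shows that the polynomial has determinant at least $1$, and $p$--adic valuations show that the rational number is an integer. Terms $\ln p$ like those in \eqref{main} appear for right-angled Artin groups in \cite{OS}.

\section{Vanishing conditions}

Let $\F$ be $\Q$ or $\F_p$. A special group $G$ is residually torsion-free nilpotent, so we can fix a bi-invariant order on it. The series with well-ordered support then form a division ring $\F((G))$. Let $\D_{\F G}$ be the division subring generated by $\F G$. It is \emph{Hughes-free}: if a subgroup maps onto $\Z$ with kernel $N$, and $t$ maps to a generator, then the powers of $t$ are linearly independent over $\D_{\F N}$.

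For a locally indicable group, a Hughes-free division ring is unique up to isomorphism over $\F G$ \cite{H}. In particular, $g\mapsto g^{-1}$ extends to an anti-automorphism of $\D_{\F G}$. For $\F=\Q$ it exists for every locally indicable group, and it is the division closure of $\Q G$ in the algebra of operators affiliated to the von Neumann algebra $\mathcal N(G)$ \cite{JL}. Set
$$b_i(G;\F)=\dim_{\D_{\F G}}H_i(G;\D_{\F G}),\qquad b_i(G)=b_i(G;\Q).$$
The $b_i(G)$ are the usual $L^2$--Betti numbers. All these numbers are multiplicative in the index, so they are defined for virtually special groups; see \cite[Section 2]{AOS2}. We say that $G$ is \emph{$L^2$--acyclic over $\F$} if all $b_i(G;\F)$ vanish, and we omit $\F$ when it is $\Q$.

A \emph{$PD_n$--group} will mean the fundamental group of a finite aspherical orientable Poincar\'e complex of dimension $n$.

\begin{Prop}\label{basic}
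Let $G$ be a special group.
\begin{description}
\item[Extensions] If a normal subgroup of $G$ is $L^2$--acyclic over $\F$, then so is $G$. Let $N$ be the kernel of an epimorphism $G\to\Z$. If $b_i(N;\F)$ is finite, then $b_i(G;\F)=0$. The converse holds if $G$ has a finite classifying space.
\item[Duality] If $G$ is a $PD_n$--group, then $b_i(G;\F)=b_{n-i}(G;\F)$. If it is also $L^2$--acyclic over $\F$, and $N$ is as above, then $b_i(N;\F)=b_{n-1-i}(N;\F)$.
\item[Virtual fibring] Suppose $G$ has a finite classifying space and is $L^2$--acyclic. Then there are a subgroup $H$ of finite index, with $H^1(H;\R)\ne0$, and an open set $U\subset H^1(H;\R)$ whose closure contains $H^1(G;\R)$, such that the kernel of every nonzero rational class in $U$ is of type $FP$ over $\Q$.
\end{description}
\end{Prop}

\begin{proof}
The first assertion follows from the Hochschild--Serre spectral sequence. Let $t\in G$ map to $1\in\Z$, and put
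$$R=\bigoplus_{i\in\Z}t^i\D_{\F N}.$$
This is a skew Laurent polynomial ring, hence a principal ideal domain, and $\D_{\F G}$ is its Ore localization. By Shapiro's Lemma, $H_i(G;R)=H_i(N;\D_{\F N})$, and this $R$--module is torsion exactly when $b_i(G;\F)=0$. A module of finite dimension over $\D_{\F N}$ is torsion, and a finitely generated torsion module has finite dimension. This proves the statements on extensions.

The first duality formula is Poincar\'e duality with coefficients in $\D_{\F G}$. For the second, all $H_i(G;R)$ are torsion, so up to the anti-automorphism
$$H_i(G;R)\cong H^{n-i}(G;R)\cong\Ext^1_R(H_{n-1-i}(G;R),R).$$
The modules $R/fR$ and $\Ext^1_R(R/fR,R)=R/Rf$ have the same dimension.

Finally, special groups are virtually residually finite rationally solvable \cite{A1}. So \cite[Theorem 5.2]{K} gives $H$ and $U=-U$ such that the rational Novikov homology of $H$ vanishes for all classes in $U$. The kernels are of type $FP$ over $\Q$ by Sikorav's criterion, in the form given in \cite[Section 5]{F}.
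\end{proof}

We will consider three statements. The first concerns all special groups. The other two are conditions on a single special group $G$ with a finite classifying space.

\begin{CondA}
Every special $PD_n$--group with $n$ odd is $L^2$--acyclic.
\end{CondA}

\begin{CondK}
Some subgroup of finite index in $G$ has an epimorphism to $\Z$ whose kernel $N$ is of type $FP$ over $\Q$ and has $b_i(N)=0$ for $i\ne k$.
\end{CondK}

\begin{CondP}
For every prime $p$ we have $b_i(G;\F_p)=0$ for $i\ne k,k+1$.
\end{CondP}

In the rest of this section we show that $\mathbf K(k)$ and $\mathbf P(k)$ imply \eqref{main}. Let $G$ be locally indicable and residually finite, with a finite classifying space $X$, and write $\D=\D_{\Q G}$. Let $C$ be the cellular chain complex of $\widetilde X$, regarded as a complex of based right $\Z G$--modules. If $G$ is $L^2$--acyclic, then $C\otimes\D$ has a Reidemeister torsion
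$$\tau\in K_1(\D)=\D^\times/[\D^\times,\D^\times],$$
defined up to $\pm G$. We normalize it so that a matrix $A$, placed between degrees $i+1$ and $i$, has torsion $[A]^{(-1)^i}$. Whenever an epimorphism $\phi\colon G\to\Z$ is given, $N$ denotes its kernel and $t$ an element with $\phi(t)=1$. If $B$ is a square matrix over $\D_{\Q N}$, then $1-Bt$ is invertible over the division ring $\D_{\Q N}((t))$, which contains $\D$. So it is invertible over $\D$.

\begin{Lemma}\label{det}
The Fuglede--Kadison determinant defines a homomorphism $\Det\colon K_1(\D)\to\R_{>0}$ with the following properties.
\begin{enumerate}
\item It is trivial on the image of $K_1(\Z G)$.
\item If $G$ is $L^2$--acyclic, then $\rho(X)$ is defined and equals $\ln\Det\tau$.
\item $\Det(1-Bt)\ge1$ for every square matrix $B$ over $\D_{\Q N}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use the results of Haagerup and Schultz \cite[Section 2]{HS}. For a finite von Neumann algebra, the affiliated operators $S$ with $\ln^+|S|$ integrable form an algebra. On it $\Det$ is multiplicative, and it contains $S^{-1}$ whenever $\Det S>0$. Each such $S$ has a Brown measure $\mu$. This is a finite positive measure on $\mathbb C$, for which $\ln^+|z|$ is integrable, with
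$$\ln\Det(\lambda-S)=\int\ln|\lambda-z|\,d\mu(z)\quad\text{for all }\lambda\in\mathbb C.$$

Since $G$ is residually finite, every matrix over $\Z G$ has determinant at least $1$ \cite[Theorem 13.3]{L}. In particular $\widetilde X$ is of determinant class. Every element of $\D$ is an entry of the inverse of a matrix over $\Q G$. Hence matrices over $\D$ belong to the above algebras, and $\Det$ is a homomorphism on the stable general linear group of $\D$. For a matrix invertible over $\Z G$, both it and its inverse have determinant at least $1$. This gives (1).

For (2), consider any finite based $\Z G$--complex $C$ that is acyclic over $\D$. Its top differential $C_m\to C_{m-1}$ is injective over $\D$, so its projection to a suitable set of basis elements is a matrix $A$ invertible over $\D$. The other basis elements of $C_{m-1}$, together with the lower terms, span a subcomplex. This subcomplex is acyclic over $\D$, and the quotient is the two-term complex given by $A$. Both $\rho$ and $\ln\Det\tau$ are additive in such sequences \cite[Theorem 3.35]{L}, and they agree on two-term complexes. So (2) follows by induction.

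For (3), let $|\zeta|=1$. The map $g\mapsto\zeta^{\phi(g)}g$ extends to a trace-preserving automorphism of $\mathcal N(G)$, and hence to affiliated operators. It fixes $B$ and multiplies $t$ by $\zeta$. Therefore $\Det(\zeta-Bt)$ does not depend on $\zeta$. Averaging over the circle gives, with $\mu$ the Brown measure of $Bt$,
$$\ln\Det(1-Bt)=\int\ln^+|z|\,d\mu(z)\ge0.$$
The integrals may be interchanged because $\ln|\zeta-z|\le\ln2+\ln^+|z|$.
\end{proof}

By (1) and (2), $\rho(X)$ depends only on $G$, and we denote it by $\rho(G)$. The next lemma is the analogue of the previous one at a finite prime.

\begin{Lemma}\label{val}
Suppose $G$ is special, and let $p$ be a prime. There is a homomorphism $v_p\colon K_1(\D)\to\Z$ which vanishes on $G$, extends the $p$--adic valuation of $\Q^\times$, and has the following properties.
\begin{enumerate}
\item $v_p(1-Bt)\le0$ for every square matrix $B$ over $\D_{\Q N}$.
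\item If $G$ is $L^2$--acyclic and satisfies $\mathbf P(k)$, then $(-1)^kv_p(\tau)\ge b_k(G;\F_p)$.
\end{enumerate}
Moreover, every special group $H$ of type $FP_m$ over $\Z$ has $b_i(H)\le b_i(H;\F_p)$ for $i\le m$.
\end{Lemma}

\begin{proof}
Let $\cO=\varprojlim\,(\Z/p^j)((G))$. Its elements are the functions $G\to\Z_p$ whose reduction modulo each $p^j$ has well-ordered support. This ring is $p$--adically complete, and $\cO/p=\F_p((G))$ is a division ring. So every nonzero element is a power of $p$ times a unit, and $\cO[1/p]$ is a division ring with a valuation $v_p$. The elements supported on a given subgroup form a division subring. By comparing supports, the division closure of $\Q G$ in $\cO[1/p]$ is Hughes-free, and we identify it with $\D$. This defines $v_p$ on $K_1(\D)$. Elements of $\D_{\Q N}$ are supported on $N$, so
$$v_p\Big(\sum a_it^i\Big)=\min_i v_p(a_i)\quad\text{for }a_i\in\D_{\Q N}.$$

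The ring $\D_{\Q N}[t]$ is Euclidean. Elementary row and column operations therefore bring $1-Bt$ to a diagonal matrix with polynomial entries $f_1,\dots,f_r$. Setting $t=0$ in these operations shows that $\prod f_j(0)$ is trivial in $K_1(\D_{\Q N})$. Hence
$$v_p(1-Bt)=\sum v_p(f_j)\le\sum v_p(f_j(0))=0.$$

A matrix over $\cO$ can be made diagonal by repeatedly pivoting on an entry of least valuation. It follows that, if $G$ is $L^2$--acyclic, then $C\otimes\cO$ is a direct sum of complexes $p^a\colon\cO\to\cO$. The change of basis does not affect $v_p(\tau)$, since $v_p$ vanishes on invertible matrices over the local ring $\cO$. A summand with $a>0$ contributes $1$ to $b_i(G;\F_p)$ in each of its two degrees. Under $\mathbf P(k)$ all such summands lie in degrees $k+1$ and $k$, and there are $b_k(G;\F_p)$ of them. This proves (2).

The construction of $\cO$ applies to any special group $H$. Diagonalization shows that the rank of a matrix over $\Z H$ is at least as large over $\D_{\Q H}$ as over $\D_{\F_pH}$. Apply this to a free resolution that is finitely generated in degrees $\le m$. The rank of the differential from degree $m+1$ is attained on a finite submatrix, so the last assertion follows.
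\end{proof}

\begin{Lemma}\label{factor}
Let $\Lambda$ be $\Z$ or $\Q$. Suppose that $N$ is of type $FP$ over $\Lambda$ and that $b_i(N)=0$ for $i\ne k$. Then $G$ is $L^2$--acyclic and
$$\tau^{(-1)^k}=w\cdot[1-Bt],$$
where $w$ comes from $K_1(\Lambda G)$ and $B$ is a square matrix over $\D_{\Q N}$.
\end{Lemma}

\begin{proof}
Let $P$ be a finite projective resolution of $\Lambda$ by right $\Lambda N$--modules. Lift the identity of $\Lambda$ to a chain map $h\colon P\to P$ with $h(xn)=h(x)\,tnt^{-1}$ for $n\in N$. The complex $P\otimes_{\Lambda N}\Lambda G$ resolves $\Lambda[t^{\pm1}]$, and its endomorphism $\Psi(x\otimes g)=h(x)\otimes tg$ induces multiplication by $t$. So the mapping cone of $1-\Psi$ resolves $\Lambda$.

Add to each $P_i$ a finitely generated projective summand that makes it free, and extend both the differential and $h$ by zero. This changes the cone by a contractible summand. The cone is now a finite free complex, homotopy equivalent to $C\otimes\Lambda$. Each $1-\Psi_i$ is invertible over $\D$. Hence $G$ is $L^2$--acyclic, and $\tau$ differs from $\prod_i[1-\Psi_i]^{(-1)^i}$ by a class from $K_1(\Lambda G)$.

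The map $h$ extends semilinearly to $P\otimes\D_{\Q N}$, where it preserves cycles and boundaries. In adapted bases $1-\Psi_i$ is block triangular. Its three diagonal blocks belong to the boundaries of degree $i$, the homology of degree $i$, and the boundaries of degree $i-1$. The boundary blocks cancel in the alternating product. For $i\ne k$ the homology consists of the added summand, where $h=0$, so its block is the identity. Only the homology block in degree $k$ remains, and it has the form $1-Bt$.
\end{proof}

\begin{Theorem}\label{reduction}
Let $G$ be a special group with a finite classifying space. If $\mathbf K(k)$ and $\mathbf P(k)$ hold, then $G$ is $L^2$--acyclic and
$$(-1)^k\rho(G)\ge\sum_p b_k(G;\F_p)\ln p.$$
\end{Theorem}

\begin{proof}
Both sides are multiplicative in the index, so we may assume that the subgroup in $\mathbf K(k)$ is $G$. Apply Lemma \ref{factor} with $\Lambda=\Q$. The group $G$ is a torsion-free subgroup of a CAT(0) group. By the theorem of Bartels and L\"uck \cite{BL} on the Farrell--Jones assembly map, $K_1(\Q G)$ is generated by $\Q^\times$ and $G$. Thus $w=[qg]$ with $q\in\Q^\times$ and $g\in G$. By Lemma \ref{val}, for every prime $p$,
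$$v_p(q)=(-1)^kv_p(\tau)-v_p(1-Bt)\ge b_k(G;\F_p).$$
By Lemma \ref{det},
$$(-1)^k\rho(G)=\ln|q|+\ln\Det(1-Bt)\ge\ln|q|=\sum_pv_p(q)\ln p.$$
The two inequalities give the theorem.
\end{proof}

\section{Removal of vertices in a cyclic cover}

In this section $L$ is a simplicial homology $2k$--manifold with the homology of a sphere, over $\Z$. This class contains the triangulations of $S^{2k}$. The link $L_v$ of an odd-dimensional simplex $v$ of $L$ is a complex of the same kind, again of even dimension. Put $W=W_{bL}$, and let $G$ be a subgroup of finite index in the commutator subgroup of $W$. Then $G$ is a special $PD_{2k+1}$--group (\cite{D}, \cite[Section 3]{AOS2}).

As in \cite{O}, let $E_L\subset bL$ be the full subcomplex on the barycentres of the simplices of even dimension. For a full subcomplex $A$ of $bL$, put $X_A=G\backslash W\Sigma_A$. Its components are aspherical, with fundamental groups $G\cap wW_Aw^{-1}$ for $w\in W$. The complex $X_{E_L}$ has dimension $k+1$.

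A \emph{link subgroup} is a group $J=G\cap wW_Aw^{-1}$, where $A=b\partial v*E_{L_v}$ and $v$ is an odd-dimensional simplex of $L$. It has normal subgroups
$$J_1=G\cap wW_{b\partial v}w^{-1},\qquad J_2=G\cap wW_{E_{L_v}}w^{-1},$$
and $J_1\times J_2$ has finite index in $J$.

\begin{Lemma}\label{remove}
Let $V$ be a $G$--module with $H_*(J;V)=0$ for every link subgroup $J$. Then $H_*(X_{E_L};V)\cong H_*(G;V)$.
\end{Lemma}

\begin{proof}
Delete from $bL$ the barycentres of the odd-dimensional simplices, one at a time, in order of decreasing dimension. Suppose that $A$ is the current complex and that $v$ is deleted next. All proper faces of $v$ are still present, and the remaining simplices that properly contain $v$ are those of even dimension. So the link of $v$ in $A$ is $A_v=b\partial v*E_{L_v}$.

The space $X_A$ is the union of $X_{A-v}$ and $X_{v*A_v}$, which meet in $X_{A_v}$. The generator $v$ has even exponent sum in every element of $G$. Hence the components of both $X_{v*A_v}$ and $X_{A_v}$ have link subgroups as fundamental groups, and these spaces have no homology with coefficients in $V$. The Mayer--Vietoris sequence gives $H_*(X_{A-v};V)\cong H_*(X_A;V)$.
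\end{proof}

Avramidi, Okun and Schreve prove that $b_i(W_{b\partial\Delta^m};\F)=0$ for $i\ne m/2$, over every field \cite[Theorem 1.1 and Section 1.1]{AOS2}. We need the following consequence of their theorem.

\begin{Lemma}\label{baryP}
The group $G$ satisfies $\mathbf P(k)$. If $G$ is $L^2$--acyclic, then so is $W_{E_L}$.
\end{Lemma}

\begin{proof}
Since $v$ has odd dimension, $J_1$ is $L^2$--acyclic over $\F$. So is $J$, by Proposition \ref{basic}. Thus Lemma \ref{remove} applies with $V=\D_{\F G}$. For dimension reasons $b_i(G;\F)=0$ for $i>k+1$, and by duality also for $i<k$. If $G$ is $L^2$--acyclic, then each component of $X_{E_L}$ has no homology with coefficients in $\D_{\Q G}$, which is the second assertion.
\end{proof}

For a cyclic cover we will need both $J_1$ and $J_2$ to be $L^2$--acyclic. This is where it matters that the manifold has odd dimension.

\begin{Lemma}\label{baryK}
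Assume $\mathbf A$. Then the kernel $N$ of any epimorphism $\phi\colon G\to\Z$ has $b_i(N)=0$ for $i\ne k$, and $G$ satisfies $\mathbf K(k)$.
\end{Lemma}

\begin{proof}
Let $R=\bigoplus t^i\D_{\Q N}$. We claim that $H_*(J;R)=0$ for every link subgroup $J$. By transfer it is enough to prove this for $J'=J_1\times J_2$. This group permutes the summands of $R$ with stabilizer $J'\cap N$, and each summand is a vector space over $\D_{\Q[J'\cap N]}$. By Shapiro's Lemma it remains to show that $J'\cap N$ is $L^2$--acyclic.

We saw that $J_1$ is $L^2$--acyclic. So is $J_2$, by $\mathbf A$ and Lemma \ref{baryP} applied to $L_v$. If $\phi$ vanishes on one of these groups, then that group is an $L^2$--acyclic normal subgroup of $J'\cap N$, and we are done. Otherwise $N_1=J_1\cap N$ and $N_2=J_2\cap N$ have finite $L^2$--Betti numbers, by Proposition \ref{basic}. By the K\"unneth formula \cite[Theorem 6.54]{L}, so does $N_1\times N_2$. The quotient of $J'\cap N$ by $N_1\times N_2$ is infinite cyclic, so Proposition \ref{basic} proves the claim.

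Lemma \ref{remove} now gives $H_*(N;\D_{\Q N})\cong H_*(X_{E_L};R)$. The right-hand side vanishes above degree $k+1$, and in degree $k+1$ it is a submodule of a free $R$--module. It is also torsion, because $G$ is $L^2$--acyclic by $\mathbf A$. So $b_i(N)=0$ for $i>k$, and by duality for $i<k$.

All of this applies equally to subgroups of finite index in $G$. Hence virtual fibring gives $\mathbf K(k)$.
\end{proof}

\section{Intersection form in characteristic two}

Let $H$ be a special group, not necessarily finitely generated. In this section we write $\D_H=\D_{\F_2H}$, or just $\D$. The group $H$ acts diagonally on $\D\otimes\D$, where the tensor product is over $\F_2$. A class $z\in H_n(H;\F_2)$ defines an \emph{intersection form} on $H^j(H;\D)$ by
$$x\cdot y=(x\cup y)\cap z\ \in\ H_{n-2j}(H;\D\otimes\D).$$
The anti-automorphism of $\D$ and change of rings give
\begin{equation}\label{torext}
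\begin{aligned}
H_i(H;\D\otimes\D)&\cong\Tor_i^{\F_2H}(\D,\D),\\
\Ext^i_{\F_2H}(\D,V)&\cong\Hom_\D\big(\Tor_i^{\F_2H}(\D,\D),V\big)
\end{aligned}
\end{equation}
for any left $\D$--module $V$. For $n=2j$ the form takes values in $\D\otimes_{\F_2H}\D=\D$, and it is the usual equivariant intersection form.

The first lemma shows that all of $H^j(H;\D)$ is isotropic when $2j<n$. Its proof uses graphs of division rings in the manner of \cite{FSP} and \cite{SP}.

\begin{Lemma}\label{iso}
For $i>0$ we have $H_i(H;\D\otimes\D)=0$ and $\Ext^i_{\F_2H}(\D,\D)=0$.
\end{Lemma}

\begin{proof}
By \eqref{torext} the two assertions are equivalent, for each $i$. We use induction on the number of generators of a right-angled Artin group containing $H$, starting with the trivial group. As a module over a subgroup $H'$, the tensor square $\D\otimes\D$ is a direct sum of copies of $\D_{H'}\otimes\D_{H'}$. Since homology commutes with directed unions, we may assume that $H$ is finitely generated.

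A right-angled Artin group is an HNN extension of one with fewer generators. So $H$ is the fundamental group of a finite graph of groups whose vertex groups $H_v$ and edge groups $H_e$ satisfy the lemma. The Mayer--Vietoris sequence proves the lemma for $i\ge2$. It remains to split an arbitrary exact sequence of $\F_2H$--modules
\begin{equation}\label{ext}
0\to\D\to V\to\D\to0.
\end{equation}

Let $\cF$ be the corresponding graph of rings. It is generated by the division rings $\D_{H_v}$ and invertible stable letters, subject to the relations of the graph of groups, extended from $H_e$ to $\D_{H_e}$. There are homomorphisms $\F_2H\to\cF\to\D$. Coproducts and HNN extensions of semifirs over division subrings are semifirs (\cite[Section 5.3]{C}, \cite{Di}; see \cite[Section 3]{FSP}), so $\cF$ is a semifir. By \cite[Section 4.5]{C}, universally inverting all full matrices over $\cF$ gives a division ring $\mathcal E$, and the rank over $\mathcal E$ is maximal among all homomorphisms from $\cF$ to division rings.

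On the other hand, $H$ is residually torsion-free nilpotent. So by \cite[Corollary 1.3]{J}, the rank over $\D$ is maximal among all homomorphisms from $\F_2H$ to division rings. Thus every matrix over $\F_2H$ has the same rank over $\mathcal E$ as over $\D$. Both division rings are generated by $\F_2H$, so they are isomorphic over $\F_2H$ \cite[Section 4.4]{C}, and hence over $\cF$.

Note that an $\F_2H'$--linear map of $\D_{H'}$--modules is $\D_{H'}$--linear, because the scalars commuting with it form a division subring. In particular, an action of $H'$ has at most one extension to $\D_{H'}$. By induction and \eqref{torext}, the sequence \eqref{ext} splits over each $H_v$, so $V$ is a $\D_{H_v}$--module. By uniqueness these structures satisfy the edge relations. Thus \eqref{ext} is a sequence of $\cF$--modules. A full $r\times r$ matrix over $\cF$ acts bijectively on $\D^r$, and hence on $V^r$. Therefore the action on $V$ extends to $\mathcal E=\D$. So \eqref{ext} is a sequence of vector spaces over $\D$, and it splits.
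\end{proof}

The second lemma replaces the anisotropy statement of \cite{O}.

\begin{Lemma}\label{aniso}
Let $2j\le n$ and $x\in H^j(H;\D)$. If $x\cdot x=0$, then $x\cap z=0$ in $H_{n-j}(H;\D)$.
\end{Lemma}

\begin{proof}
Let $T$ interchange the factors of $\D\otimes\D$. Let $\cT$ be the complex of $H$--modules with $\cT_i=\D\otimes\D$ for all $i\in\Z$ and differential $1+T$. The map $d\mapsto d\otimes d$ is additive modulo the image of $1+T$. A choice of basis over $\F_2$ shows that it is an isomorphism of $H$--modules $\D\to H_i(\cT)$.

Let $P\to\D$ be a free resolution over $\F_2H$. We first construct a chain map $f\colon P\to\cT$ inducing the identity on $H_0$. The maps $f_0$ and $f_1$ exist because $P$ is free. Suppose $f_0,\dots,f_m$ are given, with $m\ge1$. Then $f_m\partial$ takes values in cycles and defines a cocycle $P_{m+1}\to H_m(\cT)=\D$. By Lemma \ref{iso} this is the coboundary of a map $P_m\to\D$. Lift that map to the cycles of $\cT_m$ and add it to $f_m$. Now $f_m\partial$ takes values in boundaries, and $f_{m+1}$ exists. The shifts of $f$ give quasi-isomorphisms
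\begin{equation}\label{formal}
\cT\longleftarrow\bigoplus_{i\in\Z}P[i]\longrightarrow\bigoplus_{i\in\Z}\D[i].
\end{equation}

Let $Y$ be a finite-dimensional simplicial classifying space for $H$, with ordered vertices. Filter the double complex $C_m(Y;\cT_i)$ by $m$. The filtration is finite, and the spectral sequence has $E^2_{m,i}=H_m(H;\D)$. By \eqref{formal} it degenerates at $E^2$.

Represent $x$ by a cocycle and $z$ by a cycle. Let $\Delta_i$ be Steenrod's higher diagonals \cite{St} on the mod $2$ chains of $\widetilde Y$. They are equivariant, $\Delta_0$ is the Alexander--Whitney map, and
$$\partial\Delta_i+\Delta_i\partial=(1+T)\Delta_{i-1}.$$
Moreover $\Delta_i\sigma$ involves only faces of $\sigma$, and equals $\sigma\otimes\sigma$ when $\dim\sigma=i$. The cochains $u_i=(x\otimes x)\Delta_i\in C^{2j-i}(Y;\D\otimes\D)$ therefore satisfy
$$\delta u_i=(1+T)u_{i-1},\qquad u_j(\sigma)=x(\sigma)\otimes x(\sigma),\qquad u_i=0\ \text{ for }i>j,$$
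where $u_{-1}=0$. Put $a_i=u_i\cap z\in C_{n-2j+i}(Y;\cT_{-i})$. Then $\partial a_i=(1+T)a_{i-1}$, so $a=\sum a_i$ is a cycle of the total complex. It lies in filtration $n-j$, and its leading term $a_j$ represents $x\cap z$ in $E^2_{n-j,-j}$.

We show that $a$ is a boundary. The cycle $a_0$ represents $x\cdot x=0$, so $a_0=\partial e_0$. Put $e_{-1}=0$, and suppose that $\partial e_{i-1}=a_{i-1}+(1+T)e_{i-2}$ for some $i\ge1$. Since $(1+T)^2=0$, the chain $a_i+(1+T)e_{i-1}$ is a cycle. It has positive degree, so by Lemma \ref{iso} it equals $\partial e_i$ for some $e_i$. The $e_i$ vanish for large $i$, because $Y$ is finite-dimensional, and $a$ is the total boundary of $\sum e_i$. Hence $x\cap z$ is zero in $E^\infty=E^2$.
\end{proof}

\section{Sign theorems}

We first apply the two lemmas of the previous section to a $PD_n$--group and to its infinite cyclic covers.

\begin{Prop}\label{vanish}
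Let $G$ be a special $PD_n$--group.
\begin{enumerate}
\item $b_i(G;\F_2)=b_i(G)=0$ for $i\ne n/2$. In particular, $\mathbf A$ holds.
\item If $n=2k+1$ and $N$ is the kernel of an epimorphism $G\to\Z$, then $b_i(N;\F_2)=0$ for $i\ne k$.
\end{enumerate}
\end{Prop}

\begin{proof}
Cap product with the fundamental class is an isomorphism from $H^j(G;\D_{\F_2G})$ to $H_{n-j}(G;\D_{\F_2G})$. By Lemmas \ref{iso} and \ref{aniso} it is zero when $2j<n$. With duality this proves (1) over $\F_2$, and the last assertion of Lemma \ref{val} gives it over $\Q$.

For (2) we use Milnor's duality argument \cite{M}. Let $X$ be a finite simplicial classifying space for $G$, and let $Y$ be its cover with fundamental group $N$. Consider locally finite chains on $Y$ with coefficients in $\D_{\F_2N}$. They form a complex $C^\infty$. Let $C^+$ and $C^-$ be the subcomplexes of chains whose support is bounded below, respectively above, in the direction of the deck transformation. Their intersection is the complex $C^0$ of finite chains, and we have an exact sequence
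$$0\to C^0\to C^+\oplus C^-\to C^\infty\to0.$$
The complexes $C^\pm$ compute the homology of $X$ with coefficients in the two Laurent series rings $\D_{\F_2N}((t))$ and $\D_{\F_2N}((t^{-1}))$. These are division rings containing $\D_{\F_2G}$, so $C^\pm$ are acyclic by (1). Thus the connecting homomorphism is an isomorphism.

Let $c$ be the locally finite lift to $Y$ of a mod $2$ fundamental cycle of $X$. Poincar\'e duality on $X$, for the module coinduced from $\D_{\F_2N}$, says that $x\mapsto x\cap c$ is an isomorphism $H^j(N;\D_{\F_2N})\to H_{n-j}(C^\infty)$. Write $c=c^++c^-$ with supports bounded below and above. Then $z=\partial c^+$ is a finite $2k$--cycle, and the connecting homomorphism takes $x\cap c$ to $\partial(x\cap c^+)=x\cap z$. Therefore
$$\cap\,z\colon H^j(N;\D_{\F_2N})\to H_{2k-j}(N;\D_{\F_2N})$$
is an isomorphism. By Lemmas \ref{iso} and \ref{aniso}, applied to $N$, it is zero for $j<k$. Duality completes the proof.
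\end{proof}

We can now prove the main results.

\begin{Theorem}\label{FP}
Let $M$ be a closed aspherical $(2k+1)$--manifold, $k\ge1$, with virtually special fundamental group. Suppose that a subgroup of finite index in $\pi_1M$ maps onto $\Z$ with kernel of type $FP_{k-1}$ over $\Z$. Then $M$ satisfies the Torsion Sign Conjecture and the inequality \eqref{main}.
\end{Theorem}

\begin{proof}
After passing to a finite cover, $G=\pi_1M$ is a special $PD_{2k+1}$--group with such an epimorphism $\phi$. It is $L^2$--acyclic by Proposition \ref{vanish}. Let $H$ and $U$ be given by virtual fibring. By the openness theorem of Bieri and Renz \cite{BR}, all rational classes near $\phi|_H$ have kernel of type $FP_{k-1}$ over $\Z$. Some of them lie in $U$. Replacing $G$ by $H$, we obtain an epimorphism $G\to\Z$ whose kernel $N$ is both of type $FP_{k-1}$ over $\Z$ and of type $FP$ over $\Q$.

For $i<k$, Lemma \ref{val} and Proposition \ref{vanish} give $b_i(N)\le b_i(N;\F_2)=0$. By duality $b_i(N)=0$ for $i>k$ as well, so $\mathbf K(k)$ holds.

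For $i<k$ and every prime $p$ the number $b_i(N;\F_p)$ is finite, and so $b_i(G;\F_p)=0$ by Proposition \ref{basic}. By duality the same is true for $i>k+1$, so $\mathbf P(k)$ holds. Now apply Theorem \ref{reduction}.
\end{proof}

In dimension $5$ the finiteness hypothesis is automatic.

\begin{Theorem}\label{five}
Every closed aspherical $5$--manifold $M$ with virtually special fundamental group satisfies the Torsion Sign Conjecture. More precisely,
$$\rho(M)\ge\sum_p b_2(\pi_1M;\F_p)\ln p\ge0.$$
\end{Theorem}

\begin{proof}
By Proposition \ref{vanish} and virtual fibring, a subgroup of finite index maps onto $\Z$ with kernel of type $FP$ over $\Q$. Such a kernel is finitely generated, that is, of type $FP_1$ over $\Z$. So Theorem \ref{FP} applies with $k=2$.
\end{proof}

This covers the Davis manifolds of all flag triangulations of $S^4$. By \cite{A2} it also covers every closed aspherical $5$--manifold whose fundamental group is hyperbolic and cocompactly cubulated. Examples are the Gromov--Thurston manifolds cubulated in \cite{G} and the strict hyperbolizations cubulated in \cite{LR}.

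The remaining results hold in every odd dimension.

\begin{Theorem}\label{bary}
Let $L$ be any triangulation of $S^{2k}$. Then every Davis manifold of $bL$ satisfies the Torsion Sign Conjecture and the inequality \eqref{main}.
\end{Theorem}

\begin{proof}
Pass to a finite cover whose fundamental group lies in the commutator subgroup of $W_{bL}$. Lemma \ref{baryP} gives $\mathbf P(k)$. Since $\mathbf A$ holds, Lemma \ref{baryK} gives $\mathbf K(k)$. Apply Theorem \ref{reduction}.
\end{proof}

In the next theorem the monodromy is arbitrary, and $\pi_1M$ need not be virtually special.

\begin{Theorem}\label{fibred}
Let $M$ be a bundle over the circle whose fibre $F$ is a closed aspherical $2k$--manifold with virtually special fundamental group. Then $M$ satisfies the Torsion Sign Conjecture.
\end{Theorem}

\begin{proof}
Choose a characteristic subgroup $N$ of finite index in $\pi_1F$ which is a special $PD_{2k}$--group. Then $G=N\rtimes\Z$ has finite index in $\pi_1M$. It is locally indicable, and it is residually finite because $N$ is finitely generated and residually finite. By Proposition \ref{vanish}, $b_i(N)=0$ for $i\ne k$. Lemma \ref{factor} with $\Lambda=\Z$ and Lemma \ref{det} give
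$$(-1)^k\rho(G)=\ln\Det(1-Bt)\ge0.$$
\end{proof}

Theorem \ref{reduction} does not apply to all manifolds with special fundamental group. For odd $p$ there are $7$--dimensional Davis manifolds with $b_3(\,\cdot\,;\F_p)\ne0$ (\cite{AOS1}, \cite{AOS2}), and a product of three of them violates $\mathbf P(10)$.

We end with the Tomei manifold $T_n$, which consists of the real symmetric tridiagonal matrices of size $n+1$ with a given simple spectrum.

\begin{Theorem}
For all $k$ we have $(-1)^k\rho(T_{2k+1})\ge0$.
\end{Theorem}

\begin{proof}
By \cite{D2}, $T_{2k+1}$ is a Davis manifold of $b\partial\Delta^{2k+1}$, so Theorem \ref{bary} applies.
\end{proof}

\end{document}
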